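\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cl}{cl}
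\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Indivisibility of Class Numbers of Dihedral Fields\\ and a Metaplectic Kronecker--Hurwitz Relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract:}
In families of bounded degree, the known ways to rule out congruences for class numbers modulo a general prime $\ell$ vary a quadratic character. We vary a character of any odd order $m$, over any totally real field that contains $\cos(2\pi/m)$. We rule out Ramanujan-type congruences for the values at $s=0$ of the associated dihedral $L$-functions. Under hypotheses that involve only quadratic extensions, we deduce that at least $X^c$ dihedral fields of discriminant at most $X$ have relative class number prime to $\ell$. The proof rests on a new finite relation among these $L$-values, which comes from special cycles on Kubota's $m$-fold metaplectic cover.

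\smallskip\noindent
\textbf{class numbers $\cdot$ Ramanujan-type congruences $\cdot$ dihedral fields $\cdot$ metaplectic groups}\\
\textbf{MSC Primary: 11R29 $\cdot$ MSC Secondary: 11F33, 11F67, 11R42}

\bigskip

The heuristics of Cohen, Lenstra, and Martinet \cite{CL,CM} predict that many number fields with a given Galois group have relative class number prime to $\ell$, provided that $\ell$ does not divide the order of the group. Conditions at finitely many places should not change this. For general $\ell$, even the existence of infinitely many such fields is known in few cases. Hartung \cite{Ha} derived it for imaginary quadratic fields from the Kronecker--Hurwitz relation
\[
 \sum_{t^2\le 4n}H(4n-t^2)=\sum_{d\mid n}\max(d,n/d)
\]
for the Hurwitz class numbers. Kohnen and Ono \cite{KO} made his theorem quantitative, and Wiles \cite{Wi} added local conditions. Beckwith, Raum, and Richter \cite{BRR1,BRR2,BRR3} used relations of the same shape to constrain Ramanujan-type congruences $H(an+b)\equiv0\pmod\ell$, that is, divisibility forced by local conditions. There are analogues for CM quadratic extensions of a totally real field \cite{Na,Ho} and for ray class groups of real quadratic fields \cite{LM}.

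In all these results the character that varies is quadratic. The theorems of Washington \cite{Wa} and Hida \cite{Hi} treat other characters, but their orders tend to infinity. Congruence methods such as \cite{KN} treat characters of fixed order, but modulo a prime that divides this order. We know of no earlier result for general $\ell$ in which a character of fixed odd order prime to $\ell$ varies. In this paper we obtain one. It shows, for example, that for every prime $\ell\ge7$ with $\ell\equiv\pm2\pmod5$ there are infinitely many totally real dihedral quintic extensions $M$ of $\Q(\sqrt5)$ with
\[
 \ell\nmid h^-\big(M(\sqrt{-1})\big).
\]
Here $h^-$ is the relative class number of a CM field.

Fix an odd integer $m\ge3$ and a totally real field $F$ that contains $\cos(2\pi/m)$. A \emph{dihedral pair} $(K,\psi)$ consists of a totally real quadratic extension $K/F$ and a Hecke character $\psi$ of $K$ that satisfies $\psi^m=1$ and is trivial on the ideles of $F$. If $\psi$ has order $m$, then its class field $K_\psi$ is dihedral of degree $2m$ over $F$. Every totally real dihedral extension of that degree arises in this way. Two pairs \emph{agree} at a place $v$ of $F$ if some isomorphism of their completions at $v$ matches the two characters. For a Hecke character $\chi$ of $F$ we write $\chi_K=\chi\circ\mathrm N_{K/F}$. We let $\ord_\ell$ be any extension of the $\ell$-adic valuation to $\overline\Q$.

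\begin{maintheorem}\label{thm:A}
Let $k/F$ be a CM quadratic extension with character $\chi$, and let $(K_0,\psi_0)$ be a dihedral pair with $k\not\subset K_0(\mu_m)$. The character $\psi_0$ may be trivial. Let $S$ be a finite set of finite places of $F$, and let $\ell$ be a prime with $\cos(2\pi/\ell)\notin K_0$. Then there are infinitely many dihedral pairs $(K,\psi)$ that agree with $(K_0,\psi_0)$ at all places in $S$, for which $\psi$ has order exactly $m$, and that satisfy
\[
 \ord_\ell L(0,\psi\chi_K)\le\ord_\ell L(0,\psi_0\chi_{K_0}).
\]
For some $c>0$ and all large $X$, they yield at least $X^c$ fields $K_\psi$ of discriminant at most $X$.
\end{maintheorem}

The freedom to take $\psi_0=1$ lets us pass from quadratic fields to dihedral ones. Let $\mathcal M(X)$ be the set of totally real extensions $M/F$ of degree $m$ and discriminant at most $X$ whose Galois closure is dihedral of degree $2m$. Let $\omega$ be the Teichm\"uller character at $\ell$, and let $\ell^a$ be the number of $\ell$-power roots of unity in $F(\mu_\ell)$.

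\begin{maintheorem}\label{thm:B}
Assume that $m$ is prime and that the prime $\ell$ is inert in $\Q(\cos(2\pi/m))$. The following hold for some $c>0$ and all large $X$.
\begin{enumerate}
\item[(i)] Let $k\ne k'$ be CM quadratic extensions of $F$, both different from $F(\mu_m)$. If $\ell\nmid h^-(k)h^-(k')$ and $\cos(2\pi/\ell)\notin kk'$, then $\ell\nmid h^-(Mk)$ for at least $X^c$ fields $M\in\mathcal M(X)$.
\item[(ii)] Let $K_0/F$ be a totally real quadratic extension. If $\ell^aL(0,\omega_{K_0}^{-1})$ is an $\ell$-adic unit and $\cos(2\pi/\ell)\notin K_0$, then $\ell\nmid h(M)/h(F)$ for at least $X^c$ fields $M\in\mathcal M(X)$.
\end{enumerate}
\end{maintheorem}

\begin{remark}
(1) The value $L(0,\psi_0\chi_{K_0})$ is never zero. By Theorem~\ref{thm:A}, the local conditions given by $(K_0,\psi_0)$ and $S$ therefore support a Ramanujan-type congruence for at most finitely many $\ell$. This holds even if each congruence is allowed finitely many exceptions.

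(2) For given $k$ and $k'$, the hypotheses in (i) exclude finitely many $\ell$. Over $F=\Q(\sqrt5)$ the fields $F(\sqrt{-1})$ and $F(\sqrt{-3})$ have class number one, which gives the example above.

(3) Take $F=\Q(\sqrt5)$, $K_0=F(\sqrt2)$, and $\ell\ge7$. By Leopoldt's class number formula, the hypothesis in (ii) says that the $\ell$-adic logarithms of $(1+\sqrt5)/2$, $1+\sqrt2$, and $3+\sqrt{10}$ have valuation one. This holds for $\ell=7$. Hence infinitely many totally real dihedral quintic extensions of $\Q(\sqrt5)$ have class number prime to $7$.

(4) If $\ell$ is not inert, the proof still shows that one dihedral component of the $\ell$-class group vanishes; see Section~\ref{ssec:L}. It does not control the conjugate components at the same time.

(5) We do not obtain the positive proportion that the heuristics predict, and $c$ depends on a Betti number. The condition $\cos(2\pi/m)\in F$ is essential to the method, so for $m\ge5$ it does not reach dihedral extensions of $\Q$.
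\end{remark}

Our substitute for the Kronecker--Hurwitz relation is an intersection formula, in the spirit of Hirzebruch and Zagier \cite{HZ}. We intersect special cycles of Kudla and Millson \cite{KM} in a quotient of a product of hyperbolic $3$-spaces. As in the work of Jacquet and Zagier \cite{JZ}, an Eisenstein series turns each term into an $L$-value. The new step is to lift the cycles to Kubota's $m$-fold cover \cite{Ku}, where commutators supply characters of order $m$. Since cohomology has finite rank, the powers of a Hecke operator $U$ at an auxiliary prime satisfy a linear recurrence. The positive powers that occur see only characters ramified at that prime, while $U^{-1}$ also sees $(K_0,\psi_0)$. Thus the recurrence expresses the given $L$-value in terms of new ones.

\section{Preliminaries}

We write $\A$ and $\A_f$ for the adeles and finite adeles of $F$, and put $d=[F:\Q]$. The field $E=F(\mu_m)\subset\C$ is a CM quadratic extension of $F$, and a bar denotes its conjugation. Write $E=F(\delta)$, where $\Delta=\delta^2\in F$ is totally negative. Unless stated otherwise, $\chi$ is any totally odd Hecke character of $F$ of finite order. All $L$-functions are primitive and have no gamma factors.

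\subsection{$L$-values and class groups}\label{ssec:L}

Let $\varphi$ be a totally odd character of finite order of a totally real field $K$. Then $L(0,\varphi)\ne0$ by the functional equation. This value lies in $\Q(\varphi)$ and is Galois equivariant in $\varphi$ \cite{Si}. If $\varphi$ belongs to a CM quadratic extension $K'/K$, then $L(0,\varphi)$ equals $h^-(K')/|\mu(K')|$ up to a power of $2$.

Suppose that $\ell$ is odd and prime to the order of $\varphi$, and that $\varphi\ne\omega_K^{-1}$. Consider an abelian extension of $K$ of degree prime to $\ell$ through which $\varphi$ factors. The Brumer--Stark conjecture, proved away from $2$ by Dasgupta and Kakde \cite{DK}, implies that $L(0,\varphi)$ is $\ell$-integral and annihilates the $\varphi^{-1}$-component of its $\ell$-class group. This component therefore vanishes if $\ord_\ell L(0,\varphi)\le0$. We also recall Leopoldt's reflection theorem. If $\psi\ne1$ is totally even of order prime to $\ell$ and the $\omega_K\psi^{-1}$-component vanishes, then so does the $\psi$-component.

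\subsection{Kubota's cover}

For a product $A$ of local fields containing $\mu_m$, let $(\cdot,\cdot)_A$ be the product of their $m$-th Hilbert symbols. Kubota's cocycle defines a central extension of $\GL_2(E_w)$ by $\mu_m$ at each finite place $w$ of $E$. We use the following facts; see \cite{Ku} and Sections 0.1 and 0.2 of \cite{KP}.
\begin{enumerate}
\item[(M1)] For $w\nmid m$ the cover has a standard splitting over $\GL_2(\cO_w)$. These splittings define a $\mu_m$-cover of $\GL_2(E\otimes\A_f)$. Since $E$ is totally complex, Hilbert reciprocity splits it over $\GL_2(E)$.
\item[(M2)] If $x,x'$ are units of an \'etale quadratic subalgebra $A\subset\mathrm M_2(E_w)$, then the commutator of their lifts is $(\det x,\det x')_{E_w}(x,x')_A^{-1}$, for a suitable normalization of the symbol.
\end{enumerate}
The cocycle and the standard splittings are given by Hilbert symbols of rational expressions in the matrix entries. Conjugation inverts $\mu_m$, so $(\bar x,\bar x')_{E_{\bar w}}=(x,x')_{E_w}^{-1}$. It follows that $g\mapsto\bar g$ lifts to an involution $\sigma$ of the cover that inverts $\mu_m$ and respects the splittings in (M1).

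As $m$ is odd, each element of $\GL_2(F_v)$ or $\GL_2(\A_f)$ has exactly one lift fixed by $\sigma$. We use these lifts to view both groups as subgroups of the cover. For the same reason, $(\cdot,\cdot)_{E\otimes F_v}$ is trivial on $F_v^\times\times F_v^\times$.

Let $G$ be the group over $F$ with $G(F)=\{g\in\GL_2(E):\det g\in F^\times\}$. We denote preimages in the cover by a tilde. By (M2) and continuity, the scalars $\A_f^\times$ are central in $\widetilde G(\A_f)$.

\subsection{Special cycles}\label{ssec:cycles}

Consider the quadratic space
\[
 V=\{t+\delta y:\ t\in F,\ y\in\mathrm M_2(F),\ \tr y=0\},\qquad\det(t+\delta y)=t^2-\Delta y^2.
\]
It is the orthogonal sum of the norm form of $E$ and a hyperbolic plane, so it has signature $(3,1)$ at each real place. The group $G$ acts isometrically by $g\cdot x=gx\bar g^{-1}$.

Fix a totally positive $N\in F$ that is \emph{not a norm} from $E$, and let $V_N\subset G$ be the quadric $\det x=N$ in $V$. For $x\in V_N(F)$ the space $x^\perp$ is anisotropic. Indeed, if $z\perp x$ were isotropic, then $z^\perp/Fz\cong E$ would represent $N$. The group $\widetilde G(\A_f)$ acts on $\widetilde V_N(\A_f)$ by $g\cdot x=gx\sigma(g)^{-1}$. By (M1) we view $V_N(F)$ as a $G(F)$-stable subset of $\widetilde V_N(\A_f)$. A \emph{test function} is a locally constant function $\phi$ of compact support on $\widetilde V_N(\A_f)$, or on $\widetilde V_N(F_v)$, with $\phi(\zeta x)=\zeta\phi(x)$ for $\zeta\in\mu_m$.

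At each real place choose one sheet of the hyperboloid $\det z=-1$, and let $\cD$ be the product of these sheets. It is preserved by the group $G(F)^+$ of elements of totally positive determinant. For $x\in V_N(F)$, the $d$ functions $z\mapsto\langle z_v,x\rangle$ cut out and co-orient a submanifold $\cD_x\subset\cD$. Let $J\subset\widetilde G(\A_f)$ be a small compact open subgroup that fixes $\phi$. The locally finite sums
\[
 \sum_{x\in V_N(F)}\phi(g^{-1}\cdot x)\,\cD_x\times\{g\}
\]
descend to a cycle $Z(\phi)$ on the manifold
\[
 Y_J=G(F)^+\backslash\,\cD\times\widetilde G(\A_f)\,/\,\A_f^\times J.
\]
This manifold is a finite union of arithmetic quotients of $\cD$, so its cohomology is finitely generated. By reduction theory $Z(\phi)$ has finitely many components, and they are compact because $x^\perp$ is anisotropic. We obtain a $\widetilde G(\A_f)$-equivariant linear map
\[
 \phi\longmapsto\cl(\phi)\in\varinjlim_J H^d_c(Y_J,\C).
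\]
If $\phi$ is fixed by $J$ and has values in a ring $R\subset\C$, then $\cl(\phi)$ lies in the $R$-span of the image of $H^d_c(Y_J,\Z)$.

\subsection{Eisenstein series}\label{ssec:eis}

Let $\Phi=\prod_v\Phi_v$ be a Schwartz function on the row vectors $\A^2$. Assume that $\Phi_v(\eta)=(\eta_1+i\eta_2)^2e^{-\pi(\eta_1^2+\eta_2^2)}$ at all real places, and that $\Phi_v(0)=0$ at some finite place. The series
\[
 \cE(h,s)=\chi(\det h)|\det h|^s\int_{F^\times\backslash\A^\times}\sum_{0\ne\eta\in F^2}\Phi(\alpha\eta h)\,\chi(\alpha)^2|\alpha|^{2s}\,d^\times\alpha
\]
on $\GL_2(\A)$ has trivial central character and is entire in $s$. It is unchanged under $(\Phi,\chi,s)\mapsto(\widehat\Phi,\chi^{-1},1-s)$, where $\widehat\Phi$ is the symplectic Fourier transform; see \cite{JZ}.

Its value at $s=0$ is a holomorphic Hilbert modular form of parallel weight $2$. To see this, pass to $\widehat\Phi$ and $s=1$. A lowering operator turns that series into a multiple of $1-s$ times another Eisenstein series, which is regular at $s=1$ because $\Phi_v(0)=0$ at a finite place. Thus $\cE(h,0)$ defines a closed $d$-form on a Hilbert modular variety.

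\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}

We first attach characters to the points of $V_N(F)$. For $t\in F$ put
\[
 D_t=\frac{t^2-N}{\Delta},\qquad y_t=\mat0{D_t}10,\qquad x_t=t+\delta y_t.
\]
Since $N$ is not a norm, $D_t$ is not a square, and $K_t=F[y_t]$ is a quadratic field extension of $F$. It is totally real if and only if $N-t^2$ is totally positive. Each point of $V_N(F)$ is conjugate under $\GL_2(F)$ to exactly one $x_t$.

A finite idele $\alpha$ of $K_t$ lies in $\GL_2(\A_f)$, and we define $\psi_t(\alpha)\in\mu_m$ by the equation
\[
 \alpha^{-1}x_t\alpha=\psi_t(\alpha)\,x_t
\]
in the cover. The character $\psi_t$ is trivial on $K_t^\times$ by (M1), and on $\A_f^\times$ because this group is central. We extend it trivially to the infinite places. By (M2) its component at $v$ is
\begin{equation}\label{eq:psi}
 \psi_{t,v}(\alpha)=(\alpha,x_t)_{K_tE\otimes F_v}.
\end{equation}
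For an idele $\alpha$ of $K_tE$ this gives $\psi_t(\alpha\bar\alpha)=\prod_v(\alpha,x_t/\bar x_t)_{K_tE\otimes F_v}$. Hence the base change of $\psi_t$ to $K_tE$ is the Kummer character of $x_t/\bar x_t$. The first lemma shows that every dihedral pair is of this form.

\begin{lemma}\label{la:seed}
Let $(K_0,\psi_0)$ be a dihedral pair and $F_1/F$ a finite extension. There are $N$ as in Section~\ref{ssec:cycles} and $t_0\in F$ such that $(K_{t_0},\psi_{t_0})\cong(K_0,\psi_0)$ and $\sqrt N\notin F_1$.
\end{lemma}

\begin{proof}
Let the bar denote the conjugation of $K_0E/K_0$, and let $\tau$ be that of $K_0E/E$. The base change of $\psi_0$ to $K_0E$ is the Kummer character of some element $z$. The bar fixes this character and inverts $\mu_m$, while $\tau$ inverts the character and fixes $\mu_m$. Hence $\bar z\equiv\tau z\equiv z^{-1}$ modulo $m$-th powers.

Let $E'$ be the third quadratic subextension of $K_0E/F$, which is a CM field. The element $z_1=z\cdot\tau\bar z$ lies in $E'$ and satisfies $z_1/\bar z_1\equiv z^4$. A suitable power $x$ of $z_1$ therefore has $x/\bar x\equiv z$. Choose a place $v$ that is unramified in $F_1$ and inert in both $E$ and $K_0$. It splits in $E'$. Since $m$ is odd, we can multiply $x$ by an $m$-th power from $E'$ so that $N=x\bar x$ has odd valuation at $v$. Then $N$ is totally positive, it is not a norm from $E$, and $\sqrt N\notin F_1$.

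An embedding $K_0\subset\mathrm M_2(F)$ makes $x$ a point of $V_N(F)$, which we may take to be some $x_{t_0}$. The characters $\psi_{t_0}$ and $\psi_0$ have odd order and agree over a quadratic extension, so they are equal.
\end{proof}

From now on we fix such $N$ and $t_0$, and identify $(K_0,\psi_0)$ with $(K_{t_0},\psi_{t_0})$. Put $\xi=(0,1)$. Write $x_t=\prod_vx_{t,v}$ as a product of local lifts, almost all of them standard. For a test function $\phi_v$ and a Schwartz function $\Phi_v$ at a finite place with residue field of order $q_v$, define
\[
 O_v(t,s)=\int_{\GL_2(F_v)}\phi_v(h^{-1}x_{t,v}h)\,\Phi_v(\xi h)\,\chi(\det h)|\det h|^s\,dh,
\]
where $\GL_2(\cO_v)$ has volume $1$. The function $\phi_v(h^{-1}x_{t,v}h)$ transforms under $K_{t,v}^\times$ by $\psi_t$ and has compact support modulo that group. Thus $O_v(t,s)$ is a finite sum of Tate integrals, and its quotient by the Euler factor $L_v(s,\psi_t\chi_{K_t})$ is a Laurent polynomial in $q_v^{-s}$. We write $O_v^*(t)$ for the value of this quotient at $s=0$.

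We call $v$ \emph{good} if $2m$, $\Delta$, and $N$ are units at $v$ and $\chi$ is unramified at $v$. At a good place, the \emph{standard} $\phi_v$ is supported above the integral points of $V_N$ and equals $1$ on their standard lifts. The standard $\Phi_v$ is the indicator function of $\cO_v^2$.

\begin{lemma}\label{la:local}
Let $v$ be a finite place.
\begin{enumerate}
\item[(i)] Let $R$ be a ring that contains $\mu_m$ and the values of $\chi$, $\phi_v$, and $\Phi_v$. If the integrand is right invariant under a compact open subgroup whose volume lies in $R$, then $O_v^*(t)\in R$.
\item[(ii)] For good $v$ and the standard functions, $O_v^*(t)$ lies in $\Z[\mu_m,\chi]$. It vanishes unless $t\in\cO_v$. If $D_t$ is a unit, then it is a root of unity, and it equals $1$ if in addition $x_{t,v}$ is standard.
\item[(iii)] There are $\Phi_v$ and $C_v\ne0$ with the following property. For every small compact open neighborhood $\cU_v\subset F_v$ of $t_0$, there is a test function $\phi_v$ with values in $\Z[\mu_m]$ such that $O^*_v(t)\in\mu_mC_v$ for $t\in\cU_v$ and $O_v^*(t)=0$ otherwise. For $t\in\cU_v$ the pair $(K_t,\psi_t)$ agrees with $(K_0,\psi_0)$ at $v$.
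\end{enumerate}
\end{lemma}

\begin{proof}
(i) The rows of $h$ are $\xi h\cdot h^{-1}y_th$ and $\xi h$. Hence $h$ is bounded on the support of the integrand, and each value of $|\det h|$ is taken on finitely many cosets. It follows that $O_v(t,s)\in R(\!(q_v^{-s})\!)$. The inverse Euler factor lies in $R[q_v^{-s}]$.

(ii) The first claim follows from (i), and the second is clear. If $D_t$ is a unit, then $h^{-1}y_th$ is integral exactly for $h\in K_{t,v}^\times\GL_2(\cO_v)$. The integral is then $\phi_v(x_{t,v})$ times the unramified Tate integral.

(iii) Choose $\Phi_v$ on $F_v^2=\xi K_{0,v}$ whose Tate integral is the Euler factor. Let $\phi_v$ equal $1$ on a small neighborhood of $x_{t_0,v}$ and vanish outside the $\mu_m$-translates of this neighborhood. Then $O_v(t_0,s)$ is a positive multiple of the Tate integral, so $C_v=O^*_v(t_0)$ is not zero.

For $t$ near $t_0$ write $D_t=u^2D_{t_0}$ with $u$ near $1$. The matrix $\diag(u,1)$ fixes $\xi$ and conjugates $x_t$ to $x_t'=t+\delta uy_{t_0}$, and we have $\chi(u)=|u|=1$. So we may compute with $x'_t$ in place of $x_t$. The quotient $x'_t/x_{t_0}$ is an $m$-th power, and hence the two pairs agree at $v$ by \eqref{eq:psi}. Lift $x'_t$ continuously in $t$. The functions $h\mapsto\phi_v(h^{-1}x'_th)$ transform under $K_{0,v}^\times$ by the same character, and modulo this group they are supported in a fixed compact set. They are therefore independent of $t$ near $t_0$, which gives $O^*_v(t)\in\mu_mC_v$. Finally, multiply $\phi_v(x)$ by the indicator function of the condition $\frac12\tr x\in\cU_v$.
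\end{proof}

The next proposition turns relations in cohomology into relations of Kronecker--Hurwitz type.

\begin{proposition}\label{prop:global}
Let $\phi=\prod_v\phi_v$ be a test function and let $\Phi$ be as in Section~\ref{ssec:eis}, both standard at almost all places. If $\cl(\phi)=0$, then
\begin{equation}\label{eq:relation}
 \sum_{\substack{t\in F\\N-t^2\text{ totally positive}}}L(0,\psi_t\chi_{K_t})\prod_{v<\infty}O_v^*(t)=0,
\end{equation}
and only finitely many terms are nonzero.
\end{proposition}

\begin{proof}
The $t$ that contribute lie in a compact subset of $\A$, so they are finite in number. The points of trace zero in $\cD$ form a product $\cD'$ of hyperbolic planes. For a small compact open subgroup $J'$, the natural map
\[
 \GL_2(F)^+\backslash\,\cD'\times\GL_2(\A_f)\,/\,\A_f^\times J'\longrightarrow Y_J
\]
is proper. It is also transverse to $Z(\phi)$. Indeed, for $x=t+\delta y$ the function $\langle z_v,x\rangle$ on the $v$-th plane vanishes transversally along a geodesic if $y^2>0$ at $v$, and nowhere if $y^2<0$ at $v$. The preimage of $Z(\phi)$ is thus a compact $d$-cycle that is dual to the pullback of $\cl(\phi)=0$. The integral of the closed form attached to $\cE(\cdot,0)$ over this cycle vanishes.

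We compute the same integral one $t$ at a time. Only those $t$ occur for which $K_t$ is totally real. The norms from $K_t$ take all signs, so the points of $V_N(F)$ with trace $2t$ form one $\GL_2(F)^+$-orbit. Choose $h_t\in\SL_2(F_\infty)$ with $h_t^{-1}y_th_t=\diag(\sqrt{D_t},-\sqrt{D_t})$. It carries a fixed co-oriented product of geodesics to $\cD'\cap\cD_{x_t}$. Up to a nonzero constant that is independent of $t$, the contribution of $t$ is therefore the value at $s=0$ of
\[
 \int_{K_t^\times\A^\times\backslash K_{t,\infty}^\times\times\GL_2(\A_f)}\phi(h^{-1}x_th)\,\cE\big((\alpha h_t,h),s\big)\,d\alpha\,dh .
\]
The integrand has compact support, so the integral is entire in $s$. For large $\mathrm{Re}(s)$ we unfold it, using $F^2\setminus\{0\}=\xi K_t^\times$, and obtain
\[
 \int_{K_{t,\infty}^\times}\Phi_\infty(\xi\alpha h_t)\,\chi_\infty(\det\alpha)|\det\alpha|^s\,d\alpha\;\cdot\prod_{v<\infty}O_v(t,s).
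\]
At each real place the two coordinates of $\xi h_t$ have product $1/(2\sqrt{D_t})>0$. The factor at that place is hence
\[
 (2\sqrt{D_t})^s\iint2i\,|\alpha_1\alpha_2|^{s}e^{-\pi(\alpha_1^2+\alpha_2^2)}\,d\alpha_1\,d\alpha_2,
\]
which equals $2i$ at $s=0$. This yields \eqref{eq:relation}.
\end{proof}

We now construct test functions with $\cl(\phi)=0$. Enlarge $S$ so that every $v\notin S$ is good and $D_{t_0}$ is a unit there. At the places in $S$, choose functions as in Lemma~\ref{la:local}(iii). We take the sets $\cU_v$ so small that
\begin{equation}\label{eq:isolate}
 \begin{gathered}
 \text{$t_0$ is the only $t\in F$ for which $N-t^2$ is totally positive,}\\
 \text{$t\in\cU_v$ for all $v\in S$, and $t\in\cO_v$ for all $v\notin S$.}
 \end{gathered}
\end{equation}
This is possible because the set in question is finite. Fix $J$ such that it is the standard lift of $G(\cO_v)$ at each $v\notin S$, and so small at $S$ that it fixes the chosen functions and $Y_J$ is a manifold. Put $\beta=\dim H^d_c(Y_J,\C)$.

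Call a prime $\fp\notin S$ \emph{admissible} if it splits completely in $E(\sqrt N)$ and $\psi_0$ is trivial on $(K_0\otimes F_\fp)^\times$. Fix such a prime, with valuation ring $\cO$, uniformizer $\varpi$, and norm $q$. Note that $q\equiv1\pmod m$, and that $\beta$ does not depend on $\fp$. Put
\[
 R=\Z\Big[\mu_m,\chi,\frac1{q^3-q}\Big],\qquad
 P_\fp(Y)=\begin{cases}(1-\chi(\fp)Y)^2,&\text{if $\fp$ splits in $K_0$;}\\1-\chi(\fp)^2Y^2,&\text{if $\fp$ is inert in $K_0$.}\end{cases}
\]
Thus $L_\fp(s,\psi_0\chi_{K_0})=P_\fp(q^{-s})^{-1}$. We use the standard functions outside $S\cup\{\fp\}$, and write $\phi^\fp$ for the product of the $\phi_v$ with $v\ne\fp$.

Choose a place $w$ of $E$ above $\fp$. Let $\cG$ be the cover of $\SL_2(E_w)=\SL_2(F_\fp)$, and let $\nu\in\cO^\times$ satisfy $\nu^2=N$. As $m$ is odd, the map
\[
 \cG\longrightarrow\widetilde V_N(F_\fp),\qquad g\longmapsto\nu g\,\sigma(g)^{-1}
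\]
is a bijection. Under it, $\cG$ acts by left translation, $\sigma(\cG)$ by right translation, and $\GL_2(F_\fp)$ by conjugation. The point $x_t$ corresponds to an element of trace $2t/\nu$. The test functions at $\fp$ become the convolution algebra $\cH$ of locally constant functions $f$ of compact support on $\cG$ with $f(\zeta g)=\zeta^2f(g)$. We give the preimage of $\SL_2(\cO)$ volume $1$. Since $\cl$ is equivariant,
\[
 \cI=\{f\in\cH:\ \cl(\phi^\fp\otimes f)=0\}
\]
is stable under left and right translation. In particular, it is a two-sided ideal.

We need a few elements of $\cH$. Write $[u]=\diag(u,u^{-1})$, $n(b)=\mat1b01$, and $\bar n(c)=\mat10c1$. Let $\cK=\SL_2(\cO)$, and let $\cK'$ be its conjugate by $\diag(1,\varpi)$, so that $I=\cK\cap\cK'$ is upper triangular modulo $\fp$. Both groups are generated by unipotent elements, so the cover has unique splittings $\kappa$ and $\kappa'$ over them. By (M2) we have $\kappa'=\theta\kappa$ on $I$, where $\theta$ is a character of order $m$ of the upper left entry modulo $\fp$. Let $\vartheta=\theta^{-2}$ be the scalar by which $\theta$ acts on $\cH$ through convolution. It also has order $m$.

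We identify elements of $\cG$ with point masses and project measures to $\cH$. For $j\in\Z/m\Z$, let $e_j$ be the average of $\vartheta(g)^j\kappa(g)$ over $g\in I$. These are orthogonal idempotents. The averages of $\kappa(I)$ and $\kappa'(I)$ are $e_0$ and $e_1$, and $e=\sum_je_j$ is the average of $\kappa(\ker\theta)$. Put
\[
 \mathsf w=\kappa\mat01{-1}0,\qquad\mathsf w'=\kappa'\mat0{\varpi^{-1}}{-\varpi}0,\qquad T=e\mathsf we,\qquad T'=e\mathsf w'e,\qquad U=T'T.
\]
Computing in the two quotients $\SL_2(\mathbb F_q)$ of $\cK$ and $\cK'$, we get the usual relations
\begin{equation}\label{eq:hecke}
 \begin{aligned}
 Te_j&=e_{-j}T,&\qquad qT^2&=e+(q-1)e_0T,\\
 T'e_j&=e_{2-j}T',&qT'^2&=e+(q-1)e_1T'.
 \end{aligned}
\end{equation}
In particular, $T$ and $T'$ are invertible in $e\cH e$, with
\begin{equation}\label{eq:inverse}
 T^{-1}=qT-(q-1)e_0,\qquad T'^{-1}=qT'-(q-1)e_1.
\end{equation}
All these functions and their products have values in $R$.

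The next lemma gives a recurrence whose length is independent of $\fp$. The first step of its proof is the rank one case of Savin's description of Iwahori--Hecke algebras of covering groups \cite{Sa}.

\begin{lemma}\label{la:recurrence}
There are $a_1,\dots,a_{2\beta+2}\in R$ such that $e-\sum_ia_iU^{mi}\in\cI$.
\end{lemma}

\begin{proof}
Put $\Pi=(TT')^{(m-1)/2}$ and $\Pi'=(T'T)^{(m-1)/2}$, so that $U^m=\Pi'T'\Pi T$. The letters of $\Pi$ move the index of $e_0$ along the path
\[
 0,\ 2,\ -2,\ 4,\ \dots,\ m-1,\ 1-m.
\]
The last index equals $1$ in $\Z/m\Z$. On this path $T$ is never applied at the index $0$, and $T'$ is never applied at the index $1$. Hence \eqref{eq:hecke} gives $\Pi e_0=e_1\Pi$ and $\Pi'\Pi e_0=q^{1-m}e_0$. The elements $A=\Pi^{-1}T'\Pi e_0$ and $B=Te_0$ of $e_0\cH e_0$ are therefore both roots of $(Y-1)(Y+q^{-1})$, and
\[
 \Theta:=AB=q^{m-1}U^me_0.
\]
The quadratic relations show that
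\[
 \Gamma:=\Theta+q^{-2}\Theta^{-1}=AB+BA-(1-q^{-1})(A+B)+(1-q^{-1})^2e_0
\]
commutes with $A$ and $B$.

The average of $\kappa(\cK)$ is $e_\cK=(e_0+qB)/(q+1)$. The functions $\Gamma^ie_\cK=e_\cK\Gamma^ie_\cK$ are thus bi-invariant under $\kappa(\cK)$. They are also fixed by conjugation with $\diag(u,1)$ for $u\in\cO^\times$. Indeed, this conjugation acts on each double coset by an $m$-th root of unity, and its square is conjugation by $[u]$. So the test functions $\phi^\fp\otimes\Gamma^ie_\cK$ are fixed by $J$. Their classes span a finitely generated $R$-module of rank at most $\beta$, on which $\Gamma$ acts. Since $R$ is integrally closed, we find a monic $\Xi\in R[Y]$ of degree $\beta$ with $\Xi(\Gamma)e_\cK\in\cI$.

In the algebra generated by $A$ and $B$, we have $B\equiv-q^{-1}$ and $\Theta\equiv-q^{-1}A$ modulo the two-sided ideal generated by $e_\cK$. This ideal therefore contains $(\Theta+q^{-1})(\Theta-q^{-2})$. As $\Gamma$ is central in that algebra, we obtain
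\[
 \Theta^\beta\,\Xi(\Theta+q^{-2}\Theta^{-1})\,(\Theta+q^{-1})(\Theta-q^{-2})\in\cI.
\]
This is a polynomial in $\Theta$ of degree $2\beta+2$ whose constant term is a unit of $R$. It gives $(e-\sum_ia_iU^{mi})e_0\in\cI$. Finally, $Ue_jU^{-1}=e_{j+2}$ and $m$ is odd. We may thus replace $e_0$ by any $e_j$ and sum over $j$.
\end{proof}

For $r\in\Z$ define $f_r=U^rT^{-1}\mathsf w$. For $b\in\mathbb F_q^\times$ let $l_b\subset\mathbb F_q^2$ be the line spanned by $(1,b)$, and let $\Phi^{(b)}$ be the indicator function of the vectors in $\cO^2$ whose reduction spans $l_b$. Fix $b_0$ with $\vartheta(b_0)\ne1$, and put
\[
 \Phi_\fp=\Phi^{(1)}-\Phi^{(b_0)}.
\]
This function vanishes at $0$, as required in Section~\ref{ssec:eis}. We write $O^*_\fp(t;f)$ to indicate the test function.

\begin{lemma}\label{la:orbital}
For $r\ge1$ we have $O^*_\fp(t;f_r)=0$ unless $\ord_\fp t=-r$. We have $O^*_\fp(t;f_{-1})=0$ unless $\ord_\fp t\ge-1$, and
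\[
 O^*_\fp(t_0;f_{-1})\in R^\times\cdot P_\fp(1)P_\fp(q).
\]
\end{lemma}

\begin{proof}
For $r\ge1$ the function $f_r=(T'T)^{r-1}T'\mathsf w$ is supported above $I[\varpi^{-r}]\bar I$, where $\bar I$ is lower triangular modulo $\fp$. Every matrix in $\bar II$ has a unit in its upper left corner. Hence the trace has valuation $-r$ on the support. For $r=-1$, equations \eqref{eq:hecke} and \eqref{eq:inverse} give
\begin{equation}\label{eq:fminus}
 f_{-1}=q^3\,TT'T\mathsf w-q^2(q-1)\,(e_0T'T+TT'e_0)\mathsf w-q(q-1)\,e_{-1}\mathsf w.
\end{equation}
This is supported above matrices with entries in $\fp^{-1}$, which proves the second claim. It remains to compute the integral at $t_0$.

\emph{A change of variables.}
Let $\gamma\in\cK$ be the matrix that corresponds to $x_{t_0}$, and let $\mathcal C$ be its conjugacy class under $\GL_2(F_\fp)$. The characteristic polynomial of $\gamma$ is separable modulo $\fp$. Let $\epsilon$ be the number of its roots in $\mathbb F_q$, so that $\epsilon=2$ if $\fp$ splits in $K_0$ and $\epsilon=0$ otherwise. Since $\psi_0$ is trivial at $\fp$, these roots are $m$-th powers by \eqref{eq:psi}. For the same reason, the lift
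\[
 g^\dagger=h^{-1}\kappa(\gamma)h\qquad\text{of}\qquad g=h^{-1}\gamma h\in\mathcal C
\]
does not depend on $h$. All elements of $\mathcal C\cap\cK$ are conjugate under $\GL_2(\cO)$. Hence $g^\dagger=\kappa(g)$ on $\mathcal C\cap\cK$, and likewise $g^\dagger=\kappa'(g)$ on $\mathcal C\cap\cK'$.

Let $Q_g(\eta)$ be the determinant of the matrix with rows $\eta g$ and $\eta$. The map $h\mapsto(g,\eta)=(h^{-1}\gamma h,\xi h)$ is a bijection onto the pairs in $\mathcal C\times F_\fp^2$ with $Q_g(\eta)\ne0$, and $Q_g(\eta)$ is a unit multiple of $\det h$. Disintegrate the Haar measure of $\SL_2(F_\fp)$ along the trace, giving $\fp$ volume $1$, and call the resulting invariant measure on $\mathcal C$ by $\mu$. Then $|Q_g(\eta)|^{-1}d\mu(g)\,d\eta$ is a multiple of $dh$. Comparing the volumes of $1+\mathrm M_2(\fp)$ shows that the factor is a unit of $R$.

Put $z=\chi(\fp)q^{1-s}$. For a line $l\subset\mathbb F_q^2$, let $W_g(l)$ be the mean of $z^{\ord Q_g(\eta)}$ over the $\eta\in\cO^2$ whose reduction spans $l$. Up to a unit of $R$ we then have
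\begin{equation}\label{eq:orbital}
 O_\fp(t_0,s)=\int_{\mathcal C}f_{-1}(g^\dagger)\big(W_g(l_1)-W_g(l_{b_0})\big)\,d\mu(g).
\end{equation}

\emph{The means $W_g$.}
Put $\rho=(z-1)/(1-z/q)$. If $g\in\cK$, then $W_g(l)=1$ unless $l$ is one of the $\epsilon$ eigenlines of $g$ modulo $\fp$. These are simple zeros of $Q_g$, and there
\[
 W_g(l)=\sum_{i\ge1}(1-q^{-1})q^{1-i}z^i=1+\rho.
\]
If $g\notin\cK$ and $\varpi g$ is integral, then $\varpi g$ is nilpotent modulo $\fp$, and its kernel is a line $l(g)$. In coordinates in which $l(g)$ is spanned by $(0,1)$, we have $Q_g=\varpi^{-1}\alpha_1\eta_1^2+\alpha_2\eta_1\eta_2+\varpi\alpha_3\eta_2^2$ with integral $\alpha_i$ and a unit $\alpha_1$. Thus $Q_g(\varpi u,1)/\varpi$ is a quadratic polynomial in $u$ with $\epsilon$ roots modulo $\fp$, all simple. We find that
\[
 W_g(l(g))=z(1+\epsilon\rho/q),\qquad W_g(l)=z^{-1}\quad\text{for }l\ne l(g).
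\]

\emph{The three terms of \eqref{eq:fminus}.}
For $g\in\mathcal C$ in the support of the middle term, $\varpi g$ is congruent to a nonzero multiple of $\mat0100$ or $\mat0010$. Then $l(g)$ is a coordinate axis, and the integrand in \eqref{eq:orbital} vanishes.

By the Iwahori factorization, $TT'T\mathsf w$ is the average of the elements
\[
 \kappa(k_1)\,\mathsf w'\,\kappa(k_2),\qquad k_1=n(b)[u]\mat01{-1}0,\quad k_2=-\bar n(c),
\]
over $b,c\in\cO$ and $u\in(\cO^\times)^m$. Such an element lies above $g=n(b)[u\varpi]\bar n(c)$, which has trace $u\varpi+(1+bc)/(u\varpi)$. If $g\in\mathcal C$, then $bc\equiv-1\pmod\fp$ and $l(g)=l_{-b}$. In that case $k_2k_1$ lies in $I$ and has upper left entry $b/u$. Our element is conjugate to
\[
 \mathsf w'\kappa(k_2k_1)=\theta(b)^{-1}\mathsf w'\kappa'(k_2k_1),
\]
so it equals $\theta(b)^{-1}g^\dagger$. For fixed units $b$ and $u$, the trace is uniformly distributed in $\fp^{-1}$ and so has density $q^{-2}$. Each residue class of $b$ has probability $q^{-1}$, and $\vartheta(-1)=1$. Consequently, the first term of \eqref{eq:fminus} assigns total weight $\vartheta(b)^{-1}$ to the $g\in\mathcal C$ with $l(g)=l_b$.

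The element $e_{-1}\mathsf w$ is the average of $\vartheta(u)^{-1}\kappa(g)$ over the $g\in\cK$ with $g\equiv\mat{*}{u}{-1/u}{0}\pmod\fp$ and $u\in\mathbb F_q^\times$. Here the trace has density $q^{-1}$. The last term of \eqref{eq:fminus} therefore assigns weight $-\vartheta(u)^{-1}$ to the $g\in\mathcal C$ with given $u$. The line $l_b$ is an eigenline of such a $g$ exactly when $u/b$ is one of the $\epsilon$ eigenvalues, and then $\vartheta(u)=\vartheta(b)$.

The contributions that do not depend on the line cancel in \eqref{eq:orbital}. What remains is $1-\vartheta(b_0)^{-1}$ times
\[
 z(1+\epsilon\rho/q)-z^{-1}-\epsilon\rho=z-z^{-1}-\epsilon(z-1)=-z^{-1}P_\fp(q^{1-s}).
\]
The factor $1-\vartheta(b_0)^{-1}$ is a unit of $R$, because $m\mid q-1$. We divide by the Euler factor and put $s=0$ to finish the proof.
\end{proof}

Together, these results give the relation from which both theorems follow.

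\begin{proposition}\label{prop:main}
There is a constant $C$ such that for every admissible prime $\fp$ we have a finite relation
\[
 P_\fp(1)P_\fp(q)\,L(0,\psi_0\chi_{K_0})=\sum_{(K,\psi)}r_{K,\psi}\,L(0,\psi\chi_K),\qquad r_{K,\psi}\in R.
\]
Each $(K,\psi)$ in the sum is a dihedral pair that agrees with $(K_0,\psi_0)$ at $S$, and $\psi$ has order $m$. Moreover, $\fp$ is the only prime outside $S$ above which $\psi$ ramifies, and $K_\psi$ has discriminant at most $q^C$.
\end{proposition}

\begin{proof}
Multiply the relation in Lemma~\ref{la:recurrence} on the right by $f_{-1}$. This shows that $f=f_{-1}-\sum_ia_if_{mi-1}$ lies in $\cI$. We apply Proposition~\ref{prop:global} to $\phi^\fp\otimes f$ and divide by $\prod_{v\in S}C_v$. The volumes of the open subgroups of $\GL_2(\cO)$ are units of $R$. By Lemma~\ref{la:local}, all coefficients in \eqref{eq:relation} then lie in $R$. Lemmas~\ref{la:local} and~\ref{la:orbital} show that the coefficient at $t_0$ is a unit times $P_\fp(1)P_\fp(q)$.

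Any other $t$ with a nonzero coefficient lies in $\cU_v$ for $v\in S$ and is integral outside $S\cup\{\fp\}$. By \eqref{eq:isolate} it is not integral at $\fp$. Lemma~\ref{la:orbital} then gives $\ord_\fp t=-r$, where
\[
 1\le r\le m(2\beta+2),\qquad r\equiv\pm1\pmod m.
\]
The matrix in $\SL_2(F_\fp)$ that corresponds to $x_t$ thus has an eigenvalue $\lambda\in F_\fp$ of valuation $r$. So $\fp$ splits in $K_t$, and \eqref{eq:psi} becomes
\[
 \psi_{t,\fp}(\alpha_1,\alpha_2)=(\alpha_1/\alpha_2,\lambda^2)_{F_\fp}.
\]
Since $2r$ is prime to $m$, this character has order $m$ on the units. At places outside $S\cup\{\fp\}$ the element $x_t$ is a unit, so $\psi_t$ is unramified there.

The number $D_t$ is bounded at the infinite places and at $S$. It has valuation $-2r$ at $\fp$ and is integral elsewhere. Hence $K_t$ has discriminant $O(q^{2r})$. The character $\psi_t$ is tame at $\fp$ and fixed at $S$, so its conductor has norm $O(q^2)$. The implied constants and the bound for $r$ are independent of $\fp$, which gives $C$.
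\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $L_0$ be the class field of $\psi_0$, and apply Lemma~\ref{la:seed} with $F_1=L_0Ek(\mu_\ell)$. The maximal abelian subextension of $L_0E/F$ is $K_0E$. By hypothesis it contains neither $k$ nor $\cos(2\pi/\ell)$. Since $\sqrt N\notin F_1$, both $\chi$ and $\omega^2$ are nontrivial on the absolute Galois group of $L_0E(\sqrt N)$. A group is not the union of two proper subgroups. By the Chebotarev Density Theorem, a positive proportion of the primes $\fp$ therefore split completely in $L_0E(\sqrt N)$ and satisfy
\[
 \chi(\fp)=-1,\qquad\ell\nmid q^3-q.
\]
If such a prime lies outside $S$, then it is admissible. The ring $R$ is $\ell$-integral, and $P_\fp(1)P_\fp(q)=4(q+1)^2$ is a unit of $R$. Hence some pair in Proposition~\ref{prop:main} satisfies the required inequality. Different primes $\fp$ yield different fields $K_\psi$, because the ramification of $K_\psi/K$ determines $\fp$. Counting the primes with $q\le X^{1/C}$, we obtain $\gg X^{1/C}/\log X$ fields.
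\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
For a pair $(K,\psi)$ with $\psi$ of order $m$, let $M$ be a subfield of $K_\psi$ of degree $m$ over $F$. Its Galois closure over $F$ is $K_\psi$, and its discriminant is at most that of $K_\psi$. It therefore suffices to produce enough fields $K_\psi$.

(i) Let $K_0$ be the maximal totally real subfield of $kk'$, and take $\psi_0=1$. We have $k\not\subset K_0E$ because $E\ne k,k'$. Let $\chi$ and $\chi'$ be the characters of $k$ and $k'$. By the class number formula, $L(0,\chi_{K_0})=L(0,\chi)L(0,\chi')$ is an $\ell$-adic unit. Theorem~\ref{thm:A} provides pairs with $\ord_\ell L(0,\psi\chi_K)\le0$. For each of them,
\[
 L(0,\chi_M)=L(0,\chi)\prod_{j=1}^{(m-1)/2}L(0,\psi^j\chi_K).
\]
The factors of the product are Galois conjugate elements of $\Q(\cos(2\pi/m))$. As $\ell$ is inert in that field, they have the same valuation, and so $\ord_\ell L(0,\chi_M)\le0$. The roots of unity of $Mk$ lie in $k$, and their number is prime to $\ell$. The class number formula now gives $\ell\nmid h^-(Mk)$.

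(ii) Take $\chi=\omega^{-1}$ and $\psi_0=1$, and apply Lemma~\ref{la:seed} with $F_1=K_0E(\mu_\ell)$. Both $\omega^2$ and the character of $K_0/F$ are nontrivial on the absolute Galois group of $E(\sqrt N)$. As before, a positive proportion of the primes $\fp$ split completely in $E(\sqrt N)$, are inert in $K_0$, and satisfy $\ell\nmid q^3-q$. We may also require that $\ord_\ell(\chi(\fp)q-1)=a$. Indeed, this is a condition in a cyclic extension of $F$ of degree $\ell$, while the other conditions concern an extension of degree prime to $\ell$. For these primes,
\[
 P_\fp(1)P_\fp(q)=\big(1-\chi(\fp)^2\big)\big(1-\chi(\fp)^2q^2\big)
\]
has valuation $a$, so the left hand side in Proposition~\ref{prop:main} is an $\ell$-adic unit. We obtain $\gg X^{1/C}/\log X$ fields $K_\psi$ with $\ord_\ell L(0,\psi\omega_K^{-1})\le0$.

The condition $\cos(2\pi/\ell)\notin K_0$ implies that $\ell\nmid2m$. By Section~\ref{ssec:L}, the $\omega_K\psi^{-1}$-component of the $\ell$-class group of $K_\psi(\mu_\ell)$ vanishes, and hence so does the $\psi$-component. Since $\ell$ is inert in $\Q(\cos(2\pi/m))$, the numbers $\ell$ and $-1$ generate $(\Z/m\Z)^\times$. The Frobenius of the coefficient ring and the conjugation of $K/F$ thus carry this vanishing to all nontrivial powers of $\psi$. It follows that $\mathrm{Gal}(K_\psi/K)$ acts trivially on the $\ell$-class group of $K_\psi$. Taking invariants under $\mathrm{Gal}(K_\psi/M)$ shows that $M$ and $F$ have the same $\ell$-class group.
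\end{proof}

\end{document}
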